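# ON DECIDING GLOBAL STABILITY OF MULTICLASS QUEUEING NETWORKS

Claude

*Autonomous unpublished manuscript*

A queueing network is globally stable if every work-conserving scheduling policy keeps it stable. For fluid networks with two stations, this property is characterized by a linear program. An exact criterion for an arbitrary number of stations has been sought since the 1990s.

We prove that no constructive criterion exists. For one fixed network topology with Poisson arrivals, exponential service times, infinite buffers and all loads below one, no algorithm can tell from the mean service times whether the network is stable under every work-conserving policy or grows linearly under some such policy. Global stability and global weak stability of fluid networks are undecidable as well. We also obtain two positive results. A Markovian network with any number of stations is rate stable under all work-conserving policies if and only if its fluid model is globally weakly stable, an equivalence that Gamarnik and Hasenbein established for two stations. Moreover, one algorithm classifies every network except those whose fluid model is weakly stable without being stable.

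**1. Introduction.** A multiclass queueing network can be unstable although each station has enough capacity and never idles while it has work. After the examples of Lu and Kumar [18] and Rybko and Stolyar [20], it became a central problem to identify the networks in which this cannot happen. Such networks are called *globally stable*.

The main tool has been the fluid model. Its stability implies stability of the stochastic network [8, 21], and its weak stability implies rate stability [7]. For two stations the theory is very satisfactory. Bertsimas, Gamarnik and Tsitsiklis [2] characterized global stability of the fluid model by a linear program, and Dai and Vande Vate [11] found explicit conditions. Gamarnik and Hasenbein [13] showed that failure of weak stability yields a policy under which the stochastic network diverges. Their argument covers a broad class of distributions, but needs a finite decomposition property which they proved for two stations and left open in general. For a fixed policy, converses of this kind can fail [5, 10].

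With three stations, the global stability region need not be monotone in the service times, and neither the linear program of [2] nor the static priority policies determine it [9]. Zhao, Gurvich and Hasenbein [23] give a recent account of the problem and make progress for a subclass of policies.

Another line of work shows that certain stability questions have no algorithmic answer. Gamarnik [12] proved this for generalized priority policies. Gamarnik and Katz [14] proved it for a given static priority policy and a given initial state, in deterministic networks where finite buffers and zero service times are allowed. There are related results for the Skorokhod problem [15], piecewise affine maps [3] and Hawkes processes [1]. In the queueing constructions, the prescribed policy executes a computation. They give no information about global stability, where no policy is prescribed.

Our main result is that global stability is undecidable, both for Markovian networks and for fluid networks. Buffers are infinite, mean service times are positive, the load conditions hold, and no initial state is specified. The topology is fixed, so the input is just a vector of service times. We also extend the converse of [13] to Markovian networks with any number of stations, and we show that the algorithmic difficulty is confined to critical networks.

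As in [14], we start from a critical Rybko–Stolyar network, but we use it differently. We arrange that a policy can sustain congestion only by carrying out a computation, and that any error costs it a proportional part of the congestion. The policy remains free to do anything else, in which case the network drains.

Section 2 describes the model and states the results. Section 3 introduces the computing device used in the reduction, and Section 4 constructs the network. Section 5 treats its fluid model. The two positive results are proved in Section 6, and the stochastic undecidability theorem in Section 7. Section 8 lists some open questions.

## 2. Model description and the main results.

2.1. *Queueing networks and fluid models.* A *topology* consists of finitely many single-server stations and finitely many job types. Each type follows a fixed finite route, which may revisit stations. Each stage of a route is a *class* with its own infinite buffer, and $K$ denotes the number of classes. A *network* also specifies a positive arrival rate for each type and a mean service time $m_k>0$ for each class. Let $\lambda_k$ be the arrival rate of the type of class $k$. The load of station $H$ is $\rho_H=\sum_{k\in H}\lambda_km_k$. The total content of a queue length vector is denoted by $|\cdot|$.

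In the *Markovian network*, arrivals are Poisson and service times are exponential, all independent. The queue length vector is $X(t)$. A *policy* decides, as a function of the past, how each station divides its capacity among its nonempty classes. Preemption is allowed. All policies are work-conserving: a nonempty station uses its full capacity.

DEFINITION 1. The Markovian network is *globally stable* if, under every policy and from every initial state, the time to reach the empty state has finite mean. It is *globally rate stable* if $X(t)/t\to0$ almost surely under every policy.

For a stationary policy, the first property is positive recurrence of the empty state.

A *fluid solution* is a pair of continuous functions $(Q,D)$, with $D$ nondecreasing and $D(0)=0$, such that

$$Q_k(t)=Q_k(0)+D_{k^-}(t)-D_k(t)\ge0. \tag{1}$$

Here $k^-$ is the class preceding $k$, and $D_{k^-}(t)$ means $\lambda_kt$ if $k$ is first on its route. For each station $H$, the idle time $t-\sum_{k\in H}m_kD_k(t)$ must be nondecreasing, and constant on every interval where $H$ is nonempty. Serving an amount $x$ of class $k$ constitutes *work* $m_kx$. Solutions can be concatenated, and $cQ(t/c)$ is again a solution for $c>0$.

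DEFINITION 2. The fluid model is *globally stable* if there is a $C$ such that every solution has $Q(t)=0$ for $t\ge C|Q(0)|$. It is *globally weakly stable* if $Q(0)=0$ implies $Q\equiv0$.

2.2. *The main results.* An *instance* of a topology is a network with that topology, unit arrival rates, positive rational mean service times, and $\rho_H<1$ at every station.

THEOREM 1. *There is a topology for which no algorithm distinguishes between the following two kinds of instances:*

1. *the Markovian network is globally stable and globally rate stable;*
2. *under some policy, $\liminf_{t\to\infty}|X(t)|/t>0$ almost surely from every initial state.*

THEOREM 2. *There is a topology for whose instances global stability of the fluid model is undecidable. There is also one for which global weak stability is undecidable.*

In particular, these stability regions cannot be described by finitely many polynomial inequalities with rational coefficients. The next two theorems concern arbitrary networks.

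THEOREM 3. *A Markovian network is globally rate stable if and only if its fluid model is globally weakly stable. If the fluid model is not globally weakly stable, then under some policy $\liminf_{t\to\infty}|X(t)|/t>0$ almost surely from every initial state.*

The implication from weak stability to rate stability is due to Chen [7]. We prove the converse.

THEOREM 4. *There is an algorithm which, given a network with rational parameters, answers "stable" if the fluid model is globally stable and "unstable" if it is not globally weakly stable. It runs forever only in the remaining case.*

**3. Polytope machines and undecidability.** A *polytope machine* consists of a dimension $r$, a set $J\subset\{2,\dots,r\}$ of binary coordinates, and a polytope $P\subset[-1,1]^r\times[-1,1]^r$ given by rational linear inequalities. A *step* is a pair $(z,z')\in P$ with $z^i=\pm1$ for all $i\in J$. We require that every sign pattern on $J$ occur as the binary part of $z$ in some step.

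A *run* is a sequence $z_0,z_1,\dots$ whose consecutive pairs are steps. It is *balanced* if $z_{2n+1}=-z_{2n}$ for all $n$. Let $d(z,z')$ be the maximum-norm distance from $(z,z')$ to the set of steps, and put $g(z)=(1/2-|z^1|)^+$.

A machine is *profitable* if it has a periodic balanced run with $|z_n^1|\le1/2$ for all $n$ and $g(z_n)>0$ for some $n$. It is *unprofitable* if every finite sequence in $[-1,1]^r$ satisfies

$$\sum_n g(z_n)\le C_0\Big(1+\sum_n d(z_{n-1},z_n)\Big), \tag{2}$$

where $C_0$ is an absolute constant fixed in the next proof.

PROPOSITION 1. *There are two computable families of machines, in each of which $r$, $J$ and the number of inequalities are constant, with the following properties.*

(a) *Each machine of the first family has either an infinite balanced run or no infinite run, and it is undecidable which.*

(b) *Each machine of the second family is either profitable or unprofitable, and it is undecidable which.*

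We use two known facts. It is undecidable whether a Turing machine has a configuration, with arbitrary state and arbitrary infinite tape, from which it never halts [17]. The Post correspondence problem with seven pairs of words is undecidable [19]. The affine encoding of tapes and the matrix encoding of words below are standard; see [3] and [4], respectively.

PROOF. Let $\Gamma_b\subset[-1,1]^{r_0}\times[-1,1]^{r_0}$, $b\in\{\pm1\}^{r_1}$, be nonempty rational polytopes. Any finite list can be indexed in this way by repeating members. An *orbit* is a sequence whose consecutive pairs lie in $\bigcup_b\Gamma_b$. Write $z=(\xi,b,p)$, and declare the coordinates of $b$ and the scalar $p$ binary. Let $P$ be the convex hull, over all $b$, of the polytopes

$$\{((\xi,b,1),-(\xi,b,1)):\xi\in[-1,1]^{r_0}\},$$

$$\{(-(\xi,b,1),(\xi',b',1)):(\xi,\xi')\in\Gamma_b,\ b'\in[-1,1]^{r_1}\}.$$

These polytopes lie over distinct vertices of the cube of binary coordinates, so their union is exactly the set of steps. An infinite run therefore yields an infinite orbit. Conversely, an infinite orbit yields a balanced run, which can be taken periodic if the orbit is. If $r_0$, $r_1$ and the numbers of vertices of the $\Gamma_b$ are bounded, then so is the number of inequalities needed for $P$. Repeating inequalities makes this number constant.

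(a) Consider machines with a finite control and finitely many stacks, each holding an infinite binary word. An instruction pushes a bit, pops a bit and branches on it, overwrites a stack by a prescribed finite word followed by zeros, or halts.

Fix a universal machine of this kind, organized as a table interpreter. Two stacks hold the state and the two half-tapes of a Turing machine $\mathcal M$, in blocks of equal length, with every block a valid code. From a distinguished control state, the interpreter overwrites one work stack by the table of $\mathcal M$ and the other work stacks by zeros. It then performs one transition of $\mathcal M$, halting if there is none, and returns to the distinguished state. This takes at most $R$ instructions, whatever the stacks contain. Only the table and $R$ depend on $\mathcal M$, and both are computable from it.

Represent the control state by one coordinate and a stack $\omega$ by $\sum_i2\omega_i3^{-i}$. Pushing $\beta$ is the map $x\mapsto(x+2\beta)/3$ on $[0,1]$, popping $\beta$ is its inverse, and overwriting is a constant map. Add a clock coordinate, confined to $[0,1]$, which is reset to zero on leaving the distinguished state and otherwise increases by $1/R$. The graphs of the nonhalting transitions form a fixed number of polytopes with boundedly many vertices.

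An infinite computation of $\mathcal M$ gives an infinite orbit. For the converse, decode any $x\in[0,1]$ by popping for as long as possible and then appending zeros. This decoding commutes with all permitted transitions. The clock forces an infinite orbit to visit the distinguished state, and from then on the orbit decodes to an infinite computation of $\mathcal M$.

(b) Take a correspondence problem with seven pairs of words over $\{1,2\}$. For a sequence $\omega$ of indices, let $f_1,f_2$ be the two concatenations read in base 3. Appending an index acts linearly on $(f_1,f_2,1)$, and hence on its tensor square. Add a tenth coordinate $f_0$, equal to one for the empty sequence and zero otherwise. Then $1-(f_1-f_2)^2-f_0$ is positive exactly at solutions.

We thus have $10\times10$ matrices $M_1,\dots,M_7$ and vectors $u,v$ such that a solution exists if and only if $u\cdot M_\omega v>0$ for some product $M_\omega$. After positive rescaling, $\|M_i\|_\infty\le1$, $\|v\|_\infty\le1$ and $\|u\|_1\le1/2$. For $\xi=(w,\zeta)\in[-1,1]^{11}$, take the graphs of the eight maps

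$$(w,\zeta)\mapsto(1/2,M_i\zeta),\qquad (w,\zeta)\mapsto(1/2-u\cdot\zeta,\ v).$$

If a solution exists, repeating it followed by the last map shows that the machine is profitable.

Otherwise, put $\Phi(\zeta)=\sup_\omega(u\cdot M_\omega\zeta)^+$. This function is $1/2$-Lipschitz and satisfies $\Phi(M_i\zeta)\le\Phi(\zeta)$, $(u\cdot\zeta)^+\le\Phi(\zeta)$ and $\Phi(v)=0$. Let $\Psi(z)=2\Phi(p\zeta)+(1+p)g(z)/2$. Steps of both forms satisfy $g(z')\le\Psi(z)-\Psi(z')$. The functions $g$ and $\Psi$ are bounded and Lipschitz with absolute constants. Hence this inequality holds for arbitrary pairs up to an absolute multiple of $d(z,z')$. Summing gives (2). □

**4. Description of the queueing network corresponding to a polytope machine.** We construct a network $\mathcal N(\eta)$ with a parameter $\eta\ge0$. The first family of machines will use $\eta=0$, and the second a small $\eta>0$. The topology depends only on $r$, $J$, the number of inequalities and whether $\eta>0$. With $K$ its number of classes, set

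$$\alpha=\frac1{1000K^2},\qquad\delta=\frac\alpha2,\qquad\varepsilon=\alpha^3,\qquad\theta=\frac\alpha{32K},\qquad0\le\eta\le\varepsilon.$$

4.1. *Stations and routes.* Encode $z\in[-1,1]^r$ by the vector $\varphi(z)\in\mathbb R^{2r}$ with coordinates $\varphi(z)^{i\pm}=1\pm\delta z^i$. Let $\hat P=\{(\varphi(z),\varphi(z')):(z,z')\in P\}$. We write it as

$$\hat P=\{(x,x'):\ c_0\cdot(x,x')=1,\quad c_l\cdot(x,x')\le1\ \text{ for }2\le l\le h\}. \tag{3}$$

Here all entries of $c_0$ equal $1/(4r)$, and each $c_l$ has positive rational entries with sum at most 2. This is possible because, on the hyperplane $c_0\cdot y=1$, the inequality $c\cdot y\le b$ is equivalent to $(c_0+\kappa(c-bc_0))\cdot y\le1$ for any $\kappa>0$. The number $h$ does not depend on $\delta$. Put $c_1=c_0$; this duplicate matters only in Section 7.

There are two *main* stations, $A$ and $B$. The *auxiliary* stations are $F,T_0,\dots,T_h$, together with a pair $G_{i+},G_{i-}$ for each $i\in J$ and, if $\eta>0$, for $i=1$. All types arrive at rate one. Table 1 lists their routes. A service time is given in parentheses or by a mark: $\circ$ means $\varepsilon$ and $\bullet$ means $2\varepsilon$. The symbol $\Pi$ stands for the stretch $A^\bullet,T_0,T_1,\dots,T_h,A^\bullet$, called a *pass*.

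TABLE 1
*Job types and routes*

| Type | Route |
|---|---|
| I | $B^\circ,\ A(m_{\rm I}),\ F(2\alpha)$ |
| II | $A^\circ,\ B(m_{\rm II})$ |
| data $i\pm$, $1\le i\le r$ | $F(\varepsilon),B^\circ,\ \Pi,\ A^\circ,B^\bullet,B^\circ,\ \Pi,\ A^\circ,B^\bullet,B^\circ,\ A^\bullet,G_{i\pm}$ |
| equality guards, $l=0,1$ | $T_l(\varepsilon),\ B^\bullet$ |
| choice guards $i\pm$, $i\in J$ | $G_{i\pm}(\varepsilon),\ G_{i\mp}(\varepsilon),\ B^\bullet$ |
| soft guards $\pm$, if $\eta>0$ | $G_{1\pm}(\varepsilon),\ B(\eta)$ |

On its first pass, data type $i\pm$ has service time at $T_l$ equal to $\alpha$ times the coefficient of $x'^{\,i\pm}$ in $c_l$. On its second pass, it is $\alpha$ times the coefficient of $x^{i\pm}$. Its service time at $G_{i\pm}$ is $\alpha(1-\varepsilon)/(1+\delta)$ for $i\in J$, and $\alpha$ for $i=1$. This last visit is omitted if the station does not exist.

The classes $A^\circ,B^\circ$ are *transfer* classes, and the classes $B(\eta)$ are *soft*. All other classes at $A$ and $B$ are *paid*. Set $m_{\rm I}=\alpha-20r\varepsilon$, so that the paid classes at $A$ have load $\alpha$. Choose $m_{\rm II}$ so that the paid and soft classes at $B$ together have load $1-\alpha+\eta\alpha\delta/2$.

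Two features of the table are used repeatedly.

* Each transfer class feeds a paid class at the other main station whose service time is at least twice as large.
* Fluid enters the set of auxiliary stations only from outside or from a paid class of $A$.

4.2. *Load factors and value.* The table gives

$$\rho_B\le1-\alpha/2,\qquad\rho_H\le3\alpha\quad(H\ne B). \tag{4}$$

Let $W_A(t)$ and $W_B(t)$ be the paid and soft work that the fluid present at time $t$ still requires at $A$ and at $B$, respectively. The *value* of the state is $L=W_A+W_B$. We have $L\le|Q|$, and a unit of a type other than I and II has value at most $2K\varepsilon$. Arrivals add value at rate $1+\eta\alpha\delta/2$.

**5. Proof of Theorem 2.** In view of Proposition 1 and (4), it suffices to prove the following statements about the fluid models.

THEOREM 5.

(i) *If the machine has an infinite balanced run, then $\mathcal N(0)$ is not globally stable.*

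(ii) *If it is profitable, then $\mathcal N(\eta)$ is not globally weakly stable for any $\eta\in(0,\varepsilon]$.*

(iii) *If it has no infinite run, then $\mathcal N(0)$ is globally stable.*

(iv) *A rational $\eta_0>0$ can be computed from the machine such that, if the machine is unprofitable, $\mathcal N(\eta)$ is globally weakly stable for $0<\eta\le\eta_0$.*

We first describe the idea. To preserve value, a policy must let $A$ and $B$ do their paid work alternately. Data then advances in batches, one pass per cycle, and the policy can adjust the batch sizes by holding fluid at $F$.

Two consecutive batches cross the stations $T_l$ while $A$ works, which imposes the inequalities in (3). Guards must be kept away from $B$ during that time, and a station can retain fluid only while it is fully busy. The equality guards thus impose the equation in (3). The choice guards force one of $G_{i+},G_{i-}$ to be busy throughout, which means $z^i=\pm1$. The soft guards change the value by $\eta\alpha\delta(1/2-|z^1|)$ per cycle.

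5.1. *From runs to fluid solutions.* Let $(z_n)$ be an infinite balanced run, with $|z^1_n|\le1/2$ if $\eta>0$. Put $x_n=\varphi(z_n)$. Coordinatewise, let $y_n=\delta$ for odd $n$ and $y_n=\delta+1-x_n$ for even $n$. Then

$$0\le y_n\le\alpha,\qquad x_n=1+y_{n-1}-y_n.$$

For $n\ge2$, define a state $q_n$ supported on the classes $B^\circ$. It has $1-\alpha$ units of type I. The first, second and third classes $B^\circ$ of the data types hold $1-\alpha+y_{n-1}$, $x_{n-1}$ and $x_{n-2}$, respectively.

LEMMA 1. *Some fluid solution of duration at least one leads from $q_n$ to $\gamma_nq_{n+1}$. Here $\gamma_n=1$ if $\eta g(z_{n-2})=0$, and $\gamma_n>1$ otherwise.*

PROOF. *The interval $[0,\alpha]$.* Station $F$ forwards new data at the rates $1-y_n/\alpha$, and so retains $y_n$. All classes of the first pass serve at the rates $x_n/\alpha$, and those of the second at the rates $x_{n-1}/\alpha$. This is feasible by (3). It keeps $T_0$ and $T_1$ fully busy, and they retain their guards.

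The last class $A^\bullet$ of each data type serves its coordinate of $x_{n-2}$. The rate is constant except in the following two cases.

* Let $i\in J$, and suppose by symmetry that $z^i_{n-2}=1$. Put $t_0=\alpha(1-\delta)/(1+\delta)$. Station $G_{i-}$ forwards guard $i-$ as it arrives. During the last $t_0$ time units it also receives and serves data, using the remaining fraction $1-\varepsilon$ of its capacity. During that same period, $G_{i+}$ forwards guard $i+$ at rate $\alpha/t_0$. Throughout $[0,\alpha]$, station $G_{i+}$ receives and serves just enough data to be fully busy. The amounts of data served at $G_{i+}$ and $G_{i-}$ are $1+\delta$ and $1-\delta$, as required. Both guards accumulate at their second station, and $G_{i-}$ is empty until it becomes fully busy.

* Let $\eta>0$ and $x=x^{1\pm}_{n-2}<1$. For the first $\alpha(1-x)$ time units, $G_{1\pm}$ receives no data and forwards its guard. Afterwards it receives and serves data at rate $1/\alpha$ and retains the guard.

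If $x^{1\pm}_{n-2}\ge1$, the constant rate keeps $G_{1\pm}$ fully busy with data, and it retains its guard. In total, $\alpha\delta|z^1_{n-2}|$ units of soft guard are forwarded.

All data rates at $A$ are at most $2/\alpha$, so data takes less than half of its capacity. The rest goes to type I. Since the total data work is $20r\varepsilon$, exactly one unit of type I is served, at rates between $1/(2\alpha)$ and $2/\alpha$. This supplies enough work to keep $F$ fully busy. The classes $A^\circ$ are not served.

Station $B$ serves its inflow as it arrives, and uses its remaining capacity to empty its initial content proportionally. Until $B$ is empty, each class $B^\circ$ is then served at rate at least $1/(8K\varepsilon)>2/\alpha$. After that, the paid classes of $A$ fed by $B$ have nonincreasing content, which reaches zero at time $\alpha$. So no queue is negative.

*The interval $[\alpha,1]$.* Every station other than $B$ forwards new arrivals, and uses its remaining capacity to empty its stored content proportionally. This takes time at most $6\alpha$. The stored fluid goes directly to $B$ or leaves the network. Hence the cumulative inflow to each paid or soft class of $B$ is concave, and can be served at the constant rate that exhausts it at time 1.

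Station $B$ does this for all these classes except that of type II, which receives the remaining capacity. It does not serve the classes $B^\circ$. By the choice of $m_{\rm II}$, the time given to type II is $m_{\rm II}-\eta\alpha\delta g(z_{n-2})$. At time 1, the state is therefore $q_{n+1}$ plus a surplus $\eta\alpha\delta g(z_{n-2})/m_{\rm II}$ of type II at $B$.

*Using the surplus.* Write $q=q_{n+1}$. Serve each class $k$, other than the class of the surplus, at rate $1-q_{\le k}/|q|$, where $q_{\le k}$ is the content of $q$ in $k$ and its predecessors. The contents of these classes grow at the rates $q/|q|$, and all stations other than $B$ stay empty. Give the remaining capacity of $B$ to the surplus class. Since $\rho_B<1$, its service rate exceeds one. When it empties, the state is the required multiple of $q$. □

Concatenating these solutions proves (i). In case (ii), scaled copies of them lead over one period from $q_2$ to $\gamma q_2$, with $\gamma>1$. Concatenate the copies of this solution scaled by $\gamma^j$, $j\in\mathbb Z$. The durations for $j<0$ are summable, so we obtain a nonzero solution starting from zero. This proves (ii).

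5.2. *Bounds for arbitrary solutions.*

LEMMA 2. *Suppose that $|Q|\le M$ and $L\le\Lambda$ on $[s,t]$, and put $\ell=2\Lambda/\alpha+6\alpha M$. Within $[s,t]$, a station other than $B$ stays nonempty for at most $6\alpha M$ consecutive time units, and $B$ for at most $\min(\ell,2M/\alpha)$. Moreover, $|Q(t)|\le|Q(s)|+K\ell$, and $|Q(t)|\le K\ell$ if $t-s\ge K\ell$.*

PROOF. The total work in the network destined for station $H$ is at most $\rho_HM$. For $B$ it is also at most $\Lambda+K\varepsilon M$. It decreases at rate $1-\rho_H$ while $H$ is nonempty, so the first claim follows from (4).

Consider a route with $j$ classes. In any interval of length $j\ell$, these classes are empty one after another, in route order. Thus no fluid stays on the route for longer than $j\ell$. Summing over routes gives the remaining claims. □

Call an interval *$M$-high* if $|Q|\le M$ and $L\ge\theta M$ on it.

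LEMMA 3. *Suppose that $L$ increases by at most $\theta M$ over every $M$-high interval.*

(a) *If $|Q(0)|\le\theta M$, then $|Q(t)|<M$ for all $t$.*

(b) *If $|Q|\le M$ from time $s$ on, and $M$-high intervals have length at most $R$, then $|Q(t)|\le M/4$ for $t\ge s+R+M$.*

PROOF. As long as $|Q|\le M$, once $L\le\theta M$ it remains at most $2\theta M$. For $\Lambda=2\theta M$, Lemma 2 has $K\ell\le M/7$. In (a), it gives $|Q|\le\theta M+M/7$ up to the first time that $|Q|=M$, so there is no such time. In (b), $L$ has been at most $\theta M$ by time $s+R$, and the last claim of Lemma 2 applies. □

5.3. *From fluid solutions to approximate runs.* Fix a solution and a high interval. By scaling, take $M=1$. If $A$ and $B$ were both empty, then $L\le2K\varepsilon<\theta$. So the times at which $A$ is empty and those at which $B$ is empty are disjoint compact sets, which fall into finitely many alternating groups.

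Taking the last time in each group gives $a_0<b_0<a_1<\dots<a_N$ with the following properties.

* $A$ is empty at $a_n$ and fully busy on the *$A$-phase* $[a_n,b_n]$, of length $\sigma_n$.
* $B$ is empty at $b_n$ and fully busy on the *$B$-phase* $[b_n,a_{n+1}]$, of length $\tau_n$.

These two phases form *cycle $n$*. Put $s_n=\sigma_n/\alpha$. By Lemma 2, $s_n\le6$ and $\tau_n\le2/\alpha$.

The part of the interval not covered by cycles consists of at most three pieces. On each piece one main station is fully busy, so its length is at most $2/\alpha$. The transfer work of that station is then at most $K\varepsilon(1+2/\alpha)$. Hence

$$\text{these pieces together increase }L\text{ by at most }12K\varepsilon/\alpha<\theta/2. \tag{5}$$

The *waste* $e_n$ is the paid work of $B$ in the $A$-phase plus the paid work of $A$ in the $B$-phase of cycle $n$. Let $f_n$ be the amount of soft fluid served by $B$ in the $A$-phase. Write $e=\sum e_n$ and $\Delta=a_N-a_0$.

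Everything that $A$ transfers during its phase is served at a paid class of $B$ by time $b_n$. So this transfer work is at most half the paid work of $B$ in that phase. The symmetric statement holds in the $B$-phase. The paid and soft work in cycle $n$ is therefore at least $\sigma_n+\tau_n+e_n/2+\eta f_n$, and

$$L(a_N)-L(a_0)\le\tfrac12\eta\alpha\delta\Delta-\tfrac12e-\eta\sum f_n. \tag{6}$$

Paid work for $A$ arrives at rate $\alpha$, and at most $\sigma_n+e_n$ of it is done in cycle $n$. Thus

$$\alpha\Delta\le\sum\sigma_n+e+1. \tag{7}$$

Let $E_n=\sum_{|j-n|\le5}e_j$. The next three lemmas concern cycles other than the first and last five. Constants in $O(\cdot)$ can be computed from the machine, and depend on neither $\eta$ nor the solution.

LEMMA 4. *If $e_n\le\theta/4$, then $\sigma_n\ge\theta/2$. At time $a_n$, the content of all classes other than the transfer and soft classes of $B$ is $O(e_{n-1}+e_n)$.*

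PROOF. At $a_n$, station $A$ is empty, and the content of the paid classes of $B$ is served in the coming $A$-phase. At $b_n$, station $B$ is empty, and the content of the paid classes of $A$ is served in the coming $B$-phase. It follows that

$$W_B(a_n)+W_A(b_n)\le e_n+4K\varepsilon,\qquad W_A(b_{n-1})+W_B(a_n)\le e_{n-1}+e_n+4K\varepsilon.$$

The function $W_B$ increases at rate at most 1 and decreases at rate at most $\alpha$. Since $L\ge\theta$ and $4K\varepsilon\le\theta/4$, we obtain

$$\sigma_n\ge3\theta/4-e_n,\qquad\alpha\tau_{n-1}\ge3\theta/4-e_{n-1}-e_n.$$

It remains to treat the auxiliary stations. We may assume that $e_{n-1}+e_n\le\theta/4$, so that $\tau_{n-1}\ge1/(64K)$. Let $U$ be the work that the fluid now at auxiliary stations requires before it next reaches a main station or leaves. Then $U\le2K\alpha<\tau_{n-1}/2$.

While $U>0$, this work is done at rate at least one. External arrivals add to it at rate at most $K\varepsilon$. During the $B$-phase of cycle $n-1$, all other additions total $O(e_{n-1})$. Apart from these additions, $U$ thus decreases at rate at least $1/2$ whenever it is positive. Hence $U(a_n)=O(e_{n-1})$. □

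Now let $x_n\in\mathbb R^{2r}$ denote the amounts of data served in the $A$-phase of cycle $n$ by the first class of the first pass.

LEMMA 5. *Up to errors $O(E_n)$, in the $A$-phase of cycle $n$ the classes of the first pass serve $x_n$, those of the second pass serve $x_{n-1}$, and the last classes $A^\bullet$ serve $x_{n-2}$. In the $B$-phase, all these classes serve $O(E_n)$.*

PROOF. Fluid that is in a pass at some time in the $B$-phase is either still there at $a_{n+1}$, or has been served by a paid class of $A$ in that phase. By Lemma 4, its amount is $O(e_n+e_{n+1})$. The pass also holds $O(e_{n-1}+e_n)$ at $a_n$. By (1), all its classes serve the same amount in the $A$-phase, up to these errors.

Next consider the stretch $A^\circ,B^\bullet,B^\circ,A^\bullet$ following a pass, and ignore errors $O(e_n+e_{n+1})$. Its first two classes are empty at $a_n$ and $a_{n+1}$. So $B^\bullet$ serves in the $B$-phase of cycle $n$ what left the pass in the $A$-phase. Its last two classes are empty at $b_n$ and $b_{n+1}$. So $A^\bullet$ serves this same amount in the $A$-phase of cycle $n+1$. □

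LEMMA 6. *Choose $z_n\in[-1,1]^r$ so that $s_n\varphi(z_n)$ is nearest to $x_n$. Then $d(z_{n-1},z_n)=O(E_n)$. If $\eta>0$, then also*

$$f_n\ge\alpha\delta s_n|z^1_{n-2}|-O(E_n).$$

PROOF. Both claims are trivial if $E_n>\theta/4$. Otherwise, Lemma 4 bounds the nearby $s_j$ away from zero. The capacity of $T_l$ and Lemma 5 give

$$c_l\cdot(x_{n-1},x_n)\le s_n+O(E_n). \tag{8}$$

For an auxiliary station $H$, let $t_H$ be the last time in $[a_n,b_n]$ at which it is empty, or $a_n$ if there is none.

Suppose that $H$ carries an equality guard or a soft guard. In the $A$-phase it forwards at least $t_H-a_n$ units of the guard by time $t_H$. After that it is fully busy. Since $\varepsilon\le1$, the amount of guard forwarded in the phase is at least $\sigma_n$ minus the data work of $H$. All of it is served at $B$ by time $b_n$. For an equality guard this amount is $O(e_n)$, so (8) is an equality for $l=0$. For the soft guards we obtain

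$$f_n\ge\sum_\pm\big(\sigma_n-\alpha x_{n-2}^{1\pm}\big)^+-O(E_n). \tag{9}$$

Now let $i\in J$, and suppose by symmetry that $t_{G_{i+}}\le t_{G_{i-}}$. The fluid of guard $i+$ arriving in $[a_n,t_{G_{i+}}]$ has left $G_{i+}$ by $t_{G_{i+}}$, has left $G_{i-}$ by $t_{G_{i-}}$, and has left $B$ by $b_n$. Therefore $t_{G_{i+}}-a_n=O(e_n)$, and $G_{i+}$ does work $\sigma_n-O(e_n)$ in the phase. Guard $i+$ accounts for at most $\varepsilon\sigma_n+O(E_n)$ of this work. Guard $i-$ proceeds from there to $B^\bullet$, so it accounts for $O(e_n)$. The rest is data work. Consequently,

$$\max(x_{n-2}^{i+},x_{n-2}^{i-})\ge(1+\delta)s_n-O(E_n). \tag{10}$$

We use Hoffman's bound [16]: the distance to the solution set of a feasible system of linear inequalities is at most a constant times the largest violation. The constant depends only on the coefficient matrix, and is computable when that matrix is rational.

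By (3), (8) and the equality for $l=0$, the pair $(x_{n-1},x_n)$ is within $O(E_n)$ of $s_n\hat P$. The coordinates of every $\varphi(z)$ sum to $2r$. Applying the same estimate to the neighboring cycles therefore shows that $s_{n-2},\dots,s_{n+1}$ agree up to $O(E_n)$, that $x_j=s_n\varphi(z_j)+O(E_n)$ for $n-2\le j\le n$, and that $(z_{n-1},z_n)$ is within $O(E_n)$ of $P$. Only the wastes of cycles $n-4,\dots,n+2$ enter here.

Inequality (10) for cycle $n+1$ gives $|z^i_{n-1}|\ge1-O(E_n)$ for $i\in J$. A second application of Hoffman's bound, to $P$ with the signs of these coordinates fixed, proves the first claim. The second follows from (9). □

5.4. *Completion of the proof.* Suppose that the machine is unprofitable. By (7), Lemma 6, the bound $s_n\le6$ and (2),

$$\tfrac12\alpha\delta\Delta-\sum f_n\le6\alpha\delta\sum g(z_n)+O(1+e)=O(1+e). \tag{11}$$

So (6) gives $L(a_N)-L(a_0)\le-e/2+C\eta(1+e)$ with a computable $C$. For $\eta\le\eta_0=\min(\varepsilon,\theta/(2C))$, this is at most $\theta/2$. Together with (5), this verifies the hypothesis of Lemma 3 for every $M>0$. Part (a) of that lemma proves (iv).

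Suppose instead that $\eta=0$ and there is no infinite run. The hypothesis of Lemma 3 follows from (5) and (6), and (6) also gives $e\le2$. By compactness, there is an $N_0$ such that no run has $N_0$ steps. By compactness again, every sequence with $N_0$ consecutive pairs has $\sum d\ge c$, for some $c>0$. Lemma 6 now bounds $N$. Hence $M$-high intervals have length at most $CM$ for some $C$.

By Lemma 3, every solution is bounded by $|Q(0)|/\theta$, and any bound $M$ improves to $M/4$ after time $(C+1)M$. Summing these times proves (iii). □

**6. Proofs of Theorems 3 and 4.** In this section the network is arbitrary, and $\mu=\max_k1/m_k$. As in [13], we make the stochastic network follow a fluid solution and start again after a failure. The difficulty is that a solution may switch between empty and nonempty queues infinitely often. We handle this by induction on the set of classes known to be nonempty.

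We may let a policy *discard* jobs. A discarded job stays in the network, but from then on it is served only at stations with no undiscarded job. The undiscarded jobs evolve as if the others were absent, and the resulting policy is work-conserving.

6.1. *Certified moves.* Let $S$ be a set of classes, called *reservoirs*. In the *$S$-system*, fluid or Markovian, a reservoir is always available for service and its level may be negative. A station containing a reservoir is always fully busy. In the Markovian version, jobs outside $S$ may be discarded. Write $Y$ for the part of the state outside $S$ and $Z$ for the part in $S$.

A *move* is a tuple $(x,y,w,T)$ with $x,y\in\mathbb R_+^{S^c}$, $w\in\mathbb R^S$ and $T>0$. It stands for taking $Y$ from $x$ to at least $y$ within time $T$, while changing $Z$ by at least $w$. The *certified* moves are those generated by finitely many uses of the following rules.

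(R1) If a linear fluid solution of the $S$-system on $[0,T]$ has $Y\equiv0$ and $Z(T)-Z(0)>w$ in every coordinate, certify $(0,0,w,T)$.

(R2) From $(x,y,w,T)$ and $c>0$, certify any move $(x',y',w',T')$ with $x'\ge cx$, $y'\le cy$, $w'\le cw$ and $T'\ge cT$.

(R3) From $(x,y,w,T)$ and $(y,y',w',T')$, certify $(x,y',w+w',T+T')$.

(R4) From $(x,y,(w,w_k),T)$ for $S\cup\{k\}$ and $x_k\ge\max(2\mu T,-w_k)$, certify $((x,x_k),(y,x_k+w_k),w,T)$ for $S$.

(R5) From $(y,2y,w,T)$, certify $(0,y,-4\mu T\mathbf 1,3T)$.

LEMMA 7. *For every fluid solution of the $S$-system on $[s,t]$, there are certified moves $(Y(s),y,w,T)$ with $(y,w,T)$ arbitrarily close to $(Y(t),Z(t)-Z(s),t-s)$.*

PROOF. Call an interval with this property *good*. The union of two adjacent good intervals is good. Indeed, scale the second move by a factor slightly below one. A sufficiently accurate first move then ends above the start of the second, so (R2) and (R3) apply. Also, $[s,t]$ is good if $[s,t']$ is good for all $t'\in(s,t)$.

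We use downward induction on $S$. There are three basic cases, and only the first occurs when $S$ contains all classes.

*Case 1: $Y(s)=Y(t)=0$.* Linear interpolation gives a solution, since stations containing a reservoir remain fully busy and the others are empty. Apply (R1).

*Case 2: $Y\ne0$ on $[s,t]$.* There is a $c>0$ such that some coordinate of $Y$ is at least $c$ at each time. Cut the interval into pieces of length at most $c/(4\mu)$. On each piece, a class $k\notin S$ starts at level at least $c$ and stays positive. There we have a solution of the $(S\cup\{k\})$-system. The induction hypothesis and (R4) show that the piece is good.

*Case 3: $Y(s)=0$ and $Y\ne0$ on $(s,t]$.* The support of $Y$ is constant along some sequence of times decreasing to $s$. Since $Y\to0$ along it, there are $s<a<b$ arbitrarily close to $s$ with $Y(b)\ge3Y(a)$. Case 2 and (R2) certify a move

$$(Y(a),2Y(a),w,T),\qquad T\le2(b-s). \tag{12}$$

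Apply (R5) to it, and follow the result by a move approximating $[a,t]$. Letting $b\downarrow s$ shows that $[s,t]$ is good.

For a general interval, cut at the first and last zeros of $Y$. □

We say that events hold *with high probability* if they fail with probability at most $n^{-\gamma}$, for some $\gamma>0$ and all large $n$.

LEMMA 8. *Let $(x,y,w,T)$ be certified. For all large real $n$, there is a policy for the Markovian $S$-system with the following property. From any state with $Y\ge nx$, with high probability it reaches, at a stopping time at most $nT$, a state with $Y\ge ny$ in which $Z$ has changed by at least $nw$.*

PROOF. We check the rules in turn. Rules (R2) and (R3) clearly preserve the property.

For (R1), let $d_k$ be the service rates of the linear solution. Discard all jobs outside $S$. Give each available class the fraction $m_kd_k$ of its station, and assign spare capacity to any available class. With high probability, all driving Poisson processes stay within $n^{2/3}$ of their means over the relevant range.

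On this event, class $k$ has at least $d_kt-O(n^{2/3})$ departures by each time $t\le nT$. For a reservoir this is immediate. For another class it follows by induction along the route: $d_k$ equals its fluid inflow rate, all inflow had departed at its last empty time, and it has received its share since then. At a station containing a reservoir, $\sum m_kd_k=1$, so these lower bounds are also upper bounds, up to $O(n^{2/3})$. This gives the required change in $Z$.

For (R4), class $k$ starts with at least $2\mu Tn$ jobs. With high probability it completes at most $3\mu Tn/2$ services. So it keeps at least $\mu Tn/2$ jobs, and the policy for $S\cup\{k\}$ can be followed.

For (R5), the given move takes $Y\ge ny$ to $Y\ge2ny$ within time $nT$, with failure probability at most $n^{-\gamma}$ for $n\ge n_0$. Enlarge $n_0$ so that $\sum_{i\ge0}(2^in_0)^{-\gamma}\le1/2$. An *attempt* has two parts.

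First, discard all jobs outside $S$ and share each station equally among its available classes for one time unit. Repeat this until $Y\ge n_0y$. Each trial has the same positive chance of success, since a suitable finite sequence of arrivals and services produces such a state. Second, perform the doublings for $n=n_0,2n_0,4n_0,\dots$ until one fails, and then begin a new attempt.

Each attempt continues forever with probability at least $1/2$. Let $W$ be the time at which the doublings of this final attempt begin. An attempt fails at doubling $i$ with probability at most $(2^in_0)^{-\gamma}$, having spent at most $2^{i+1}n_0T$ on doublings. Put $\gamma'=\min(\gamma,1)/2$. Subadditivity of $t^{\gamma'}$ and Wald's identity give $\mathbb EW^{\gamma'}<\infty$.

For $n\ge n_0$, a state with $Y\ge ny$ is reached by time $W+2nT$. With high probability this is at most $3nT$, and each reservoir has lost at most $4\mu Tn$ jobs. □

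6.2. *Proof of Theorem 3.* Take a solution with $Q(0)=0$ and $Q(t)\ne0$, and let $s$ be its last zero before $t$. With $S=\varnothing$, (12) is a certified move that doubles a nonzero vector. It is built by (R2) and (R3) from moves produced by (R4). Its realization at scale $n$ therefore keeps at least $cn$ jobs in the network throughout, with high probability, for some $c>0$. Count a violation of this bound as a failure.

Run the procedure for (R5) forever. Almost surely $W<\infty$. At a time $t$ during doubling $i$ of the final attempt, we have $t\le W+2^{i+1}n_0T$ and $|X(t)|\ge c2^in_0$. Thus $\liminf|X(t)|/t\ge c/(2T)$. The other implication is the theorem of Chen [7] quoted in Section 2. □

6.3. *Proof of Theorem 4.* Weak stability fails if and only if some certified move for $S=\varnothing$ doubles a nonzero vector. We have just shown one direction. Conversely, such a move gives a policy with $\limsup|X(t)|/t>0$, which excludes weak stability by [7]. For each finite pattern of rules, the existence of real parameters yielding such a move is a first-order sentence over the reals, and these sentences are decidable [22]. Enumerating the patterns detects failure of weak stability.

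By scaling and iteration, global stability holds if and only if there is an integer $T$ such that no solution has $|Q(0)|\le1$ and $|Q(T)|\ge1/2$. Let $C$ be a common Lipschitz constant for all solutions. Call a piecewise linear pair $(Q,D)$ with mesh $1/N$ an *$N$-approximation* if it satisfies (1), monotonicity and the capacity constraints, and a station idles in a mesh interval only if its content at the left endpoint is at most $C/N$.

Interpolating a solution gives an $N$-approximation. By the Arzelà–Ascoli theorem, bounded $N$-approximations with $N\to\infty$ have a subsequence converging to a solution. So global stability holds if and only if, for some $T$ and $N$, no $N$-approximation has $|Q(0)|\le1$ and $|Q(T)|\ge1/2$. Each pair $(T,N)$ is checked by finitely many linear programs. The algorithm runs the two searches in parallel. □

**7. Proof of Theorem 1.** We use the second family of machines. A profitable machine gives an instance of kind 2, by Theorems 5(ii) and 3. For small $\eta$, an unprofitable machine gives a globally rate stable network, by Theorems 5(iv) and 3. The following proposition completes the proof.

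PROPOSITION 2. *A rational $\eta_1>0$ can be computed from a machine of the second family such that, if the machine is unprofitable, the Markovian network $\mathcal N(\eta)$ is globally stable for $0<\eta\le\eta_1$.*

The fluid model may be critical here, so it does not settle the question. Stability comes from the duplicated station. To avoid waste, $T_0$ and $T_1$ must serve the same jobs in the same time. With $M$ jobs present, their independent service times force an average waste of order $\sqrt M$ per cycle.

PROOF. Fix a policy, a constant $C_*$ and a large integer $M$. Measure time and numbers of jobs in units of $M$. Consider initial states of size at most $C_*$ and times up to $C_*\sqrt M$. Put $\iota=(\log M)^2/M$. Terms $o(1)$ refer to $M\to\infty$ and may depend on $\eta$ and $C_*$. In the estimates for cycles, constants in $O(\cdot)$ are computable and depend on neither. All estimates are uniform in the policy.

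*Step 1: a typical event.* Consider the sequences of interarrival times of each type and of service times of each class. For $l=0,1$, let also $w_l(j)$ be the unscaled time that $T_l$ devotes to data between successive data completions. All data classes at these two stations have mean service time $\alpha/(4r)$. Counting processes without common jumps become independent unit Poisson processes when time-changed by their continuous compensators [6]. Hence $w_0$ and $w_1$ are independent i.i.d. exponential sequences under any policy; we extend them independently if necessary. Shift the index of $w_1$ by the initial number of data jobs at $T_1$, so that these many terms precede $w_1(1)$.

Only the first $C'M^{3/2}$ terms of each sequence matter, where $C'$ depends on $C_*$. Divide each sequence by its mean and cut it into *blocks* of $M$ terms. The *fluctuation* of a block is its largest absolute centered partial sum, divided by $M$.

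Also cut the positive indices into *segments* of length $8KM/\alpha$. Call a segment *tilted* if every stretch of at least $\theta M$ indices in it has $\sum(w_0(j)-w_1(j))\ge\sqrt M$. By Donsker's theorem, applied to a narrow tube around a steep line, this has probability at least some $p>0$ for large $M$. The constant $p$ depends only on the topology.

Outside an event whose probability decays faster than every power of $M$, the following hold.

(G1) All centered partial sums, divided by $M$, are $o(1)$.

(G2) Any $j$ consecutive normalized terms have a sum between $\frac78j-(\log M)^2$ and $\frac98j+(\log M)^2$.

(G3) Any $j$ consecutive blocks have total fluctuation at most $2j/\sqrt M+o(1)$.

(G4) Among any $j$ consecutive segments, at least $pj-o(\sqrt M)$ are tilted.

Indeed, (G1), (G2) and (G4) follow from Chernoff bounds. By Doob's inequality, $\sqrt M$ times a fluctuation has mean at most 2 and bounded moments of every order. This gives (G3).

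*Step 2: the estimates of Section 5.* On this event, consider a high interval and define cycles as before, taking $a_n$ and $b_n$ just before the relevant jumps. Work still means $m_k$ times the number of completions. All conservation identities then remain exact, and only comparisons with elapsed time change.

By (G1), Lemma 2, estimate (5) and the lower bounds on phase lengths hold up to $o(1)$. A cycle with $e_n\le\theta/4$ thus lasts at least $\theta/3$, and $N=O(\Delta+e)$.

The only other comparison with time in Lemmas 4 and 5 is that $U$ decreases at rate $1/2$. By (G2), this holds on every interval up to $O(\iota)$. So the content and flow estimates of these lemmas hold with an additional error $O(\iota)$.

Let $\nu_n$ be the total fluctuation of the blocks in use during cycle $n$. Inequalities (8)–(10) compare arrivals or work with time within one phase, at a cost $O(\nu_n+\iota)$. So Lemma 6 holds with each $e_j$ replaced by $e_j+\nu_j+\iota$. Since queues are bounded on a high interval, each block is in use there for a bounded time. It therefore meets $O(1)$ cycles with $e_n\le\theta/4$. In the other cycles, $\nu_n=o(1)\le e_n$. By (G3),

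$$\sum\nu_n=O(e+\Delta/\sqrt M)+o(1).$$

The balance (6) needs a finer treatment, since its errors are not multiplied by $\eta$. Applying (G1) once to the whole of $[a_0,a_N]$ gives

$$L(a_N)-L(a_0)=(1+\tfrac12\eta\alpha\delta)\Delta-(\text{time spent on paid and soft classes})+o(1).$$

By (G2), the waste of cycle $n$ takes time at least $\frac78e_n-O(\iota)$. The transfers made by each main station in its own phase take total time at most $\frac9{16}e_n+O(\iota)$. Soft service in the $A$-phase takes time at least $\eta f_n-O(\eta\nu_n+\iota)$. In the same way, (7) holds with $e+1$ replaced by $O(e+1)$. Repeating (11), we obtain

$$L(a_N)-L(a_0)\le-e/4+\eta\,O(1+e+\Delta/\sqrt M)+o(1+e). \tag{13}$$

*Step 3: waste is unavoidable.* Let $l\in\{0,1\}$. In the $A$-phase, $T_l$ forwards $O(e_n)$ of its guard. By (G2), it is therefore busy with data for all but $O(e_n+\iota)$ of that phase. By Lemma 5, it spends $O(E_n+\iota)$ on data in the $B$-phase.

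Let $j_n$ be the unscaled number of data completions at $T_0$ by time $a_n$. The shifted count at $T_1$ differs from $j_n$ by the data content of $T_1$, which is bounded in Lemma 4. Using (G2) again,

$$\frac1M\sum_{j_n<j\le j_{n+1}}w_l(j)=\sigma_n+O(E_n+\iota),\qquad l=0,1. \tag{14}$$

We always have $j_{n+1}-j_n\le4KM/\alpha$. If $E_n$ is below a small constant, then (14) also gives $j_{n+1}-j_n\ge\theta M$.

Every segment between $j_5$ and $j_{N-5}$ contains the index range of a whole cycle $n$. If the segment is tilted, subtracting the two equations (14) shows that $E_n\ge c/\sqrt M$, with $c>0$ computable. Since queues are bounded, $j_{N-5}-j_5\ge(\Delta-O(1))M$ whenever $N\ge10$; otherwise $\Delta=O(1)$. Thus (G4) gives

$$e\ge c'\Delta/\sqrt M-o(1),$$

with $c'>0$ computable. Substituting in (13), we can compute $\eta_1\le\eta_0$ such that, for $\eta\le\eta_1$,

$$L(a_N)-L(a_0)\le\theta/4-c'\Delta/(8\sqrt M)+o(1).$$

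In the original units, $L$ therefore increases by less than $\frac45\theta M$ over an $M$-high interval. Such an interval has length at most $CM^{3/2}$, with $C$ independent of $C_*$.

*Step 4: recurrence.* Let $x=|X(0)|$ be large, and choose a power of two $M\in[x/\theta,2x/\theta)$. The proof of Lemma 3 tolerates errors $o(M)$. Apply its part (a) at scale $M$, and its part (b) at the scales $M,M/4,\dots$ until the bound is at most $x/2$. The number of scales is bounded, and we choose $C_*$ to cover the total time at each of them.

This yields a constant $C''$ such that $|X(C''x^{3/2})|\le x/2$, except with probability smaller than every power of $1/x$. On the exceptional event, $|X|$ is at most $x$ plus the number of arrivals. Hence, for all $x\ge x_0$ and all policies,

$$\mathbb E|X(C''x^{3/2})|^2\le x^2/2\le x^2-C''x^{3/2}.$$

Sampled at the corresponding successive times, $|X(t)|^2+t$ is a supermartingale until $|X|<x_0$. So this set is reached in mean time at most $x^2$.

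From that set, the network empties within one time unit with probability bounded below. It suffices that there be no arrival and that the jobs present need total service at most one. The second moment of $|X|$ after such a trial is bounded. Repeating the argument shows that the emptying time has finite mean. □

**8. Conclusion.** Global stability of multiclass queueing networks admits no constructive characterization, even in the Markovian model with a fixed topology. The fluid model nevertheless determines global rate stability exactly, and every noncritical network has a finite certificate of stability or of instability.

Several questions remain. Our topologies are large, and we do not know whether global stability is decidable for three stations. The hard instances are at or near criticality, as Theorem 4 requires, and we have not determined whether the largest globally stable arrival rate can be approximated. Finally, Theorem 3 is proved for exponential distributions. We expect it to hold for the wider class considered in [13].
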